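\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\ga}{\mathtt{a}}
\newcommand{\gb}{\mathtt{b}}
\newcommand{\gs}{\mathtt{s}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\START}{\mathsf{START}}
\newcommand{\CHECK}{\mathsf{CHECK}}
\newcommand{\REPLY}{\mathsf{REPLY}}
\newcommand{\HELLO}{\mathsf{HELLO}}
\newcommand{\ACK}{\mathsf{ACK}}

\begin{document}
\title{Interactive Coding for Quantum Protocols with Small Memory}
\author{Claude}
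\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In interactive coding, Alice and Bob want to run a protocol over a channel on which an adversary corrupts a constant fraction of the transmissions. Classical protocols can be protected with little extra memory by saving a few checkpoints. A quantum state cannot be saved in this way, and the known schemes for quantum protocols use memory linear in the length $T$ of the protocol.

We show that an additive $\polylog(T)$ memory overhead suffices. Every $T$-round quantum protocol can be simulated in $O(T)$ rounds and polynomial time over a quantum channel of constant dimension, with no entanglement or key shared in advance, even if a $\frac12-\eps$ fraction of the rounds is corrupted. This fraction of rounds is optimal. It covers any adversary who corrupts $\frac14-\eps$ of the individual transmissions, where the previous scheme with linear memory tolerated $\frac16-\eps$.
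\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that Alice and Bob each operate a small quantum computer, and that they want to hold a long conversation over a link that an adversary, Eve, can tamper with. Every message depends on the earlier ones, and the state that the two computers share exists in a single copy. They would like to finish with the state that they would have obtained over a perfect link.

Quantum protocols can be very long while needing very little memory. For example, the distributed search protocol for set disjointness on $n$-bit inputs~\cite{BCW98} exchanges about $\sqrt n$ messages, yet works on only $O(\log n)$ qubits.

For classical protocols, noise resilience costs little memory. A protocol with $T$ rounds and space $s$ can be protected against a constant fraction of errors in space $O(s\log T)$~\cite{EHKKRS23,FHRW24}. The parties save $O(\log T)$ earlier states and return to one of them when something goes wrong. For quantum protocols, the no-cloning theorem forbids such checkpoints.

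Brassard, Nayak, Tapp, Touchette and Unger~\cite{BNTTU19} found another way to recover from errors. Their parties teleport every message, and they undo mistakes by running the protocol backwards. To do so they distribute and store $\Theta(T)$ EPR pairs, and they record everything that has happened so far. For the search protocol, this increases the number of qubits exponentially. The cost can look unavoidable. Eve may impersonate Bob for a constant fraction of the conversation, and a single qubit teleported to her is lost for good. Can quantum protocols be made noise resilient in small memory at all?

We show that they can. Our scheme has constant rate, needs no prior setup, and adds only $\polylog(T)$ qubits and bits to the memory of each party.

\subsection{The Model}

We use the plain model of~\cite{BNTTU19}.

\begin{itemize}
\item \textbf{Protocols.} Alice holds a register $\sA$ and Bob holds a register $\sB$. Their input is any state of $\sA\sB$, possibly entangled with a reference $\sR$. A qubit $\sC$ starts with Alice in the state $\ket0$. In round $t\in[T]$, Alice applies a unitary $U_t$ to $\sA\sC$ and sends $\sC$ to Bob, who applies a unitary $V_t$ to $\sB\sC$ and sends it back. The output is the final state of $\sA\sB\sR$.

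\item \textbf{Simulations.} A simulation has $N$ rounds. In each, Alice sends $q$ qubits to Bob and then Bob sends $q$ qubits to Alice. The parties have black-box access to their own unitaries and their inverses. They may use private randomness, prepare fresh qubits, measure, and discard. A party's \emph{memory overhead} is the largest number of qubits and bits that it ever holds besides $\sA$ or $\sB$. The simulation has \emph{error} $\eta$ if, on every input, its output is within trace distance $\eta$ of that of the protocol.

\item \textbf{Noise.} Eve has unlimited memory and computing power. She acts on the $i$'th transmission and her memory by an isometry, which we expand in Pauli operators on the transmission as $\sum_P P\otimes E_{i,P}$. She \emph{corrupts at most $B$ rounds} if
\[
E_{2N,P_{2N}}\cdots E_{1,P_1}\ket0=0
\]
whenever $(P_1,\dots,P_{2N})$ is nontrivial in more than $B$ rounds. Corrupting at most $B$ transmissions is defined in the same way.
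\end{itemize}
Thus Eve may choose the positions of her errors adaptively and in superposition. In a corrupted round she controls both transmissions.

\subsection{Our Results}

Our main theorem is the following. Constants and polynomials may depend on $\eps$, and a call to a black box counts as one unit of time.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. There is a constant $q$ such that for all $T$ and $0<\eta<\frac12$, every $T$-round protocol has a simulation with
\[
N=O(T)+\polylog(T/\eta)
\]
rounds, memory overhead $\polylog(T/\eta)$ and running time $\poly(T/\eta)$, whose error is at most $\eta$ against every adversary who corrupts at most $(\frac12-\eps)N$ rounds. The parties share nothing in advance.
\end{theorem}

An adversary who corrupts a $\frac14-\eps$ fraction of the $2N$ transmissions corrupts at most $(\frac12-2\eps)N$ rounds. The scheme of~\cite{BNTTU19} tolerates a $\frac16-\eps$ fraction of the transmissions, uses memory $\Theta(T)$, and is not computationally efficient. Theorem~\ref{thm:main} improves on all three counts. To our knowledge, no earlier scheme had memory overhead $o(T)$ at any constant error rate.

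\paragraph{A Short Shared Pool.} On the way we prove that a little prior entanglement lets the parties survive the loss of almost every round.

\begin{theorem}\label{thm:pool}
If the parties start with $O(\log^2(T/\eta))$ EPR pairs, then Theorem~\ref{thm:main} holds against adversaries who corrupt at most $(1-\eps)N$ rounds.
\end{theorem}

This covers a $\frac12-\eps$ fraction of the transmissions. The same fraction is achieved in~\cite{BNTTU19} over a classical channel, with $\Theta(T)$ shared EPR pairs.

\paragraph{Optimality.} With nothing shared in advance, Alice cannot convey even one bit $x$ if $\lceil N/2\rceil$ rounds may be corrupted. Let $\mathcal A_0$ be a copy of Alice with $x=0$. Let $\mathcal A_1$ be a copy with $x=1$ that receives only zeros during the first $\lfloor N/2\rfloor$ rounds. Whichever bit the real Alice has, Eve can simulate the other copy and arrange that Bob talks to $\mathcal A_0$ in those rounds and to $\mathcal A_1$ afterwards. Bob's state is then independent of $x$. So the constant $\frac12$ in Theorem~\ref{thm:main} is optimal.

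\paragraph{Qubit Channels.} A transmission of $q$ qubits can be sent one qubit at a time. Hence both theorems give constant rate, a constant tolerable error fraction and polylogarithmic memory overhead on a channel that carries single qubits.

\subsection{Discussion}

We have not optimized the rate or the exponent of the logarithm. It would be interesting to reach rate close to $1$ at low noise in small memory. We also do not claim that $\frac14$ is optimal when errors are counted per transmission. Finally, as in~\cite{BNTTU19}, the protocol is given in unitary form. Any intermediate measurements must be made coherent, and the qubits needed for this count as part of $\sA$ and $\sB$.

\subsection{Related Works}

\paragraph{Coding for Quantum Communication.} The closest work is~\cite{BNTTU19}. We use its method of teleporting messages and undoing wrong steps, driven by a tree code~\cite{Sch96} whose symbols are authenticated as in~\cite{FGOS15}. Leung et al.~\cite{LNSTYY21} recycle entanglement to obtain rate close to $1$ at low noise, over alphabets of polynomial size. Their parties also keep a record of the whole simulation. Verifying EPR pairs by random checks, and using a short key to authenticate the production of a longer one, are standard in entanglement purification and key distribution~\cite{BDSW96,LC99,BCGST02}.

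\paragraph{Classical Coding with Small Memory.} Interactive coding with a multiplicative $O(\log T)$ memory overhead was obtained for oblivious noise in~\cite{CLPS20} and for adaptive noise in~\cite{EHKKRS23,FHRW24}. Running a tree code on logarithmically long pieces, with a synchronization step in between, is due to Brakerski and Kalai~\cite{BK12}. Low-space decoding of a one-way stream is studied in~\cite{GZ23,GGS24}.

\paragraph{Streaming Algorithms.} Gupta and Zhang~\cite{GZ23} combine unreliable decodings in small space by keeping a running confidence in the current guess, so that the loss in resilience is only additive across a recursion. We use running confidences in the same way, together with the frequent-items algorithm of Misra and Gries~\cite{MG82}. Our tournament is a form of the merge-and-reduce sampling used for quantile summaries~\cite{MRL98,ACHPWY13}.

\section{Overview of Techniques}

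A first attempt is to make EPR pairs only as they are needed. Suppose that the parties already share a small pool of them. They spend some to simulate a few rounds, and they measure others to obtain secret keys. With the keys they authenticate a check on newly sent pairs, and those that pass refill the pool.

This fails in two ways. Eve can let the classical messages through while spoiling all of the new pairs, so that the pool runs dry. She can also provoke wrong steps faster than they are undone, so that the record of what must be undone grows without bound.

\paragraph{Slowing down.} We work in phases of $K=\Theta(\log(T/\eta))$ steps, and each phase spends $O(K)$ EPR pairs. The parties keep a \emph{level}, which rises by one after a failed phase and falls by a large constant after a successful one. Each step is stretched over a number of rounds exponential in the level, and the new pairs are taken from secret random rounds. To make a phase fail, Eve must corrupt nearly all of it. The level never exceeds $O(\log N)$, and both the deficit in the pool and the record of wrong steps are bounded by $O(K)$ times the level. Since the level falls much faster than it rises, slow phases that succeed waste little time. This gives Theorem~\ref{thm:pool}.

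\paragraph{Creating the first pool.} With nothing shared, the parties must keep a few of the pairs that Alice sends without Eve knowing which. If they choose independently, then they need about $\sqrt N$ memory to have any pair in common. If Alice announces her choice in advance, then Eve destroys it. If she announces it afterwards, then Bob has already thrown it away.

Instead, Alice reveals her choice gradually. She runs a knockout tournament among the stretches of pairs that she has sent, and she keeps announcing the current survivors. Eve can destroy a stretch before she knows whether it will survive. She can also suppress the announcements so that Bob drops it, but this gets more expensive as the stretch gets older. Bob maintains a confidence for each stretch, which rises when he hears it announced and decays otherwise. He drops the stretch when the confidence runs out. This rule bounds his memory whatever Eve does.

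Eve sees the survivors and adapts to them. However, the stretches that she has made Bob doubt are always the most recent ones. This leaves few enough possibilities for a union bound, and the proportion of useful survivors drops only by a small additive amount in each round of the tournament.

\paragraph{Authenticating without a key.} The surviving pairs must still be checked. A message that has been repeated for more rounds than Eve can corrupt is certainly genuine. Waiting that long once for Alice's check and again for Bob's answer would give resilience only $\frac13$ of the rounds. So Bob answers every plausible version of the check right away, each on a separate set of pairs. The two waits then overlap, which gives $\frac12$.

\paragraph{Outline.} Section~\ref{sec:prelim} collects known tools. Section~\ref{sec:tools} describes how messages are sent and pairs are checked, and sets up the analysis. Sections~\ref{sec:pool} and~\ref{sec:plain} prove Theorems~\ref{thm:pool} and~\ref{thm:main}, respectively.

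\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
\begin{itemize}
\item Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$.
\item We fix a power of two $\gamma\le\min(\eps,1)/20$.
\item $K=\Theta(\log(T/\eta))$ is a power of two, and $N$ is the least power of two that is at least $5T/\gamma^3+K^{11}$.
\item A quantity is \emph{negligible} if it is $N^{O(1)}2^{-\Omega(K)}$. We take the constant in $K$ large enough that $\log N\le K$, that $K$ exceeds any constant we need, and that the final negligible error is at most $\eta$.
\item An \emph{ebit} is a perfect EPR pair, and $\Phi$ denotes a product of ebits. The Bell basis consists of the states $(P\otimes I)\Phi$ for Paulis $P$. To \emph{test} two registers is to measure whether they are in the state $\Phi$.
\end{itemize}

\subsection{Error-Correcting Codes}

We need three kinds of codes. The first is obtained by concatenating a Reed--Solomon code with a greedily chosen inner code.

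\begin{theorem}[\cite{GS99,GI01}]\label{thm:list}
For every constant $R$ there is an alphabet $\Sigma$ such that for all large $n$ there is a code $\{0,1\}^{Rn}\to\Sigma^n$ in which distinct codewords agree in at most $\gamma^2n/4$ positions. In time $\poly(n)$ one can encode, and one can list all messages whose codewords agree with a given word in at least $\gamma n$ positions.
\end{theorem}

By inclusion--exclusion the list has at most $2/\gamma$ entries, whatever $R$ is.

\begin{theorem}[\cite{ALT01,LZ23}]\label{thm:qecc}
There is a constant $c>0$ such that for all large $n$ there is a stabilizer code on $n$ qubits that encodes at least $cn$ qubits and corrects errors on any $cn$ qubits, with construction, encoding and decoding in time $\poly(n)$.
\end{theorem}

\begin{lemma}[Tree codes~\cite{Sch96}]\label{lem:tree}
For every constant $g$ there are a constant $g'$ and a map $\TC$ that encodes up to $K$ symbols of $g$ bits online, each into a symbol of $g'$ bits, with the following property. If two strings of length $u$ first differ at position $s$, then their encodings agree in at most $\gamma(u-s+1)$ of the positions $s,\dots,u$. The map can be found and evaluated in time $2^{O(K)}$ and space $O(K)$.
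\end{lemma}

\begin{proof}
Put $\TC(x)_v=\sum_{i\le v}G_{v-i}x_i$ for random binary $g'\times g$ matrices $G_0,\dots,G_{K-1}$. By linearity and shift invariance it suffices to consider the strings of each length $\ell$ with nonzero first symbol. The $\ell$ symbols encoding such a string are independent and uniform, so more than $\gamma\ell$ of them vanish with probability at most $2^{\ell-\gamma g'\ell}$. A union bound succeeds when $\gamma g'\ge g+3$. Find the matrices by exhaustive search.
\end{proof}

\subsection{Sampling and Covering}

The next statement is the Chernoff bound for a walk on an explicit $8$-regular expander.

\begin{theorem}[\cite{GG81,Hea08}]\label{thm:walk}
From a uniform seed of $4K$ bits one can compute $v_1,\dots,v_K\in\{0,\dots,2^K-1\}$ in time $\poly(K)$ so that, for any functions $f_1,\dots,f_K$ with values in $[0,1]$ and averages $\mu_1,\dots,\mu_K$,
\[
\Pr\Big[\sum_u f_u(v_u)\le\sum_u\mu_u-\gamma K\Big]\le2^{-\Omega(K)}.
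\]
\end{theorem}

We also use a discrete form of the rising sun lemma.

\begin{lemma}\label{lem:cover}
Give the positions $1,\dots,n$ nonnegative weights of total $W$, and let $\theta>0$. Call an interval \emph{heavy} if its weight exceeds $\theta$ times its length, and \emph{light} otherwise.
\begin{enumerate}
\item[(a)] At most $W/\theta$ positions are right endpoints of heavy intervals.
\item[(b)] The right endpoints of light intervals have total weight at most $\theta n$.
\end{enumerate}
The same holds for left endpoints.
\end{lemma}

\begin{proof}
Take the last position of the kind in question and an interval witnessing it, and repeat to the left of that interval. This covers all such positions by disjoint intervals. In (a) they are heavy, so their total length is at most $W/\theta$. In (b) they are light, so their total weight is at most $\theta n$.
\end{proof}

\section{Broadcasts and Harvests}\label{sec:tools}

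Every transmission is divided into a constant number of parts. The \emph{tracks} carry classical symbols, which are measured on arrival. A round is \emph{faithful} if all of its classical symbols, in both directions, arrive unchanged.

Alice's transmissions also have \emph{lanes} of $b$ qubits each, for a constant $b$ fixed in Section~\ref{sec:pool}. On every lane and in every round she sends her partner's half of $b$ fresh ebits. Her half and the register that Bob receives form a \emph{pair}. Each party discards its half at once unless told to keep it.

\subsection{Broadcasts}

To \emph{broadcast} a message of $O(n)$ bits with block length $n$, the sender divides the rounds into consecutive blocks of $n$. In each block it sends the codeword from Theorem~\ref{thm:list} on a track. The receiver list decodes each block. A block is \emph{audible} if it has at least $\gamma n$ faithful rounds. The message is on the list of every audible block.

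\paragraph{Authenticated broadcasts.} These have block length $K$ and use a one-time key $(k_0,k_1)\in\mathbb F_{2^K}^2$, as in~\cite{WC81}. The sender splits the message into $O(1)$ field elements $m_1,m_2,\dots$ and appends the tag $k_0+\sum_i m_ik_1^i$. The receiver \emph{accepts} the first list entry that has a correct tag.

Suppose that the key is uniform and secret. Until a message that was not sent is accepted, the receiver's decisions reveal nothing about the key beyond the one tag. Each list entry containing such a message has a correct tag with probability $O(2^{-K})$. So the probability that one is ever accepted is negligible.

\paragraph{Broadcasts with confidences.} These use no key. The receiver keeps a table of at most $\Lambda=2/\gamma^2$ messages, each with a \emph{confidence}; absent messages have confidence $0$. After each block, it increases the confidence of each listed message by the number of positions in which its codeword agrees with the block. Then, while the table has more than $\Lambda$ entries, it subtracts the smallest confidence from all of them and deletes those that reach zero.

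\begin{lemma}\label{lem:conf}
Suppose that the blocks of the broadcast so far contain $f$ faithful and $d$ unfaithful rounds. Then the true message has confidence at least $f-2\gamma N$, and every other message has confidence at most $d+\gamma N$.
\end{lemma}

\begin{proof}
The increases total at most $2N/\gamma$. Each subtraction applies to more than $\Lambda$ entries, so any one message loses at most $2N/(\gamma\Lambda)=\gamma N$. The true message gains at least $f-\gamma N$, because the inaudible blocks contain at most $\gamma N$ faithful rounds. Any other message gains at most $d+\gamma^2N/4$, by the distance of the code.
\end{proof}

\subsection{Harvests}

A \emph{harvest} turns $n\ge K$ pairs into ebits, where $n$ is a power of two. Bob may lack his halves of some of the pairs. Let $a=\lceil2/(c\gamma^2)\rceil$, with $c$ as in Theorem~\ref{thm:qecc}. We will have $b>a$.

\begin{algo}[Harvest]\leavevmode
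\begin{enumerate}
\item For each pair, Alice applies a uniformly random Clifford unitary $C$ to her half and measures the first $a$ qubits. Her \emph{challenge} lists the unitaries and the outcomes.
\item For each pair that he holds, Bob applies $\overline C$ and measures the first $a$ qubits. The pair \emph{passes} if his outcome equals Alice's. The unmeasured qubits of a pair form its \emph{residue}. If fewer than $\gamma^2n$ pairs pass, his \emph{answer} is ``fail.''
\item Otherwise Bob selects $\gamma^2n$ passing pairs. He prepares fresh ebits and encodes one half of each, using $b-a$ codewords of length $\gamma^2n$ from Theorem~\ref{thm:qecc}. He teleports the $i$'th qubit of every codeword through the $i$'th selected residue. His answer lists the selection and the teleportation outcomes.
\item Given the answer, Alice applies the teleportation corrections and decodes.
\end{enumerate}
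\end{algo}

Both messages have $O(n)$ bits. Let $\mathcal S$ be the span of the Bell basis states of the selected residues in which at most $c\gamma^2n$ residues differ from $\Phi$.

\begin{lemma}\label{lem:harvest}
Let the pairs be in any state when Alice draws her unitaries. Suppose that whenever Bob selects pairs using her genuine challenge, we measure whether the residues lie in $\mathcal S$ before he teleports.
\begin{enumerate}
\item[(a)] The probability of obtaining the outcome ``not in $\mathcal S$'' is at most $2^{-n}$.
\item[(b)] After the outcome ``in $\mathcal S$,'' Alice's last step with Bob's genuine answer produces at least $(b-a)c\gamma^2n$ ebits, exactly and in tensor product with everything else.
\end{enumerate}
\end{lemma}

\begin{proof}
Nothing acts on Bob's halves while he waits for the challenge, so in (a) we may suppose that he receives it at once. For fixed unitaries, the event is then diagonal in the Bell basis. We may therefore suppose that each pair is in a state $(P\otimes I)\Phi$. The operation $C\otimes\overline C$ replaces $P$ by $CPC^\dagger$. If $P=I$, the residue is $\Phi$. Otherwise $CPC^\dagger$ is a uniform nonidentity Pauli, and the pair passes with probability at most $2^{-a}$, independently of the others. So more than $c\gamma^2n$ such pairs pass with probability at most $2^n2^{-ac\gamma^2n}\le2^{-n}$.

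For (b), write the state as $\sum_P(P\otimes I)\Phi\otimes\ket{\varphi_P}$, where each $P$ acts on at most $c\gamma^2n$ residues. In the term indexed by $P$, teleportation delivers the codewords with the error $\pm P$. The code corrects every linear combination of these errors.
\end{proof}

Alice's last step acts only on registers that nobody else touches. In the analysis we may therefore treat it as done as soon as Bob has answered.

\subsection{The Referee}

We analyze a \emph{monitored} execution. It includes a referee, who sees all classical values and can reach all registers, including discarded ones. She raises an \emph{alarm} in the following cases.
\begin{enumerate}
\item[(R1)] She makes the measurement of Lemma~\ref{lem:harvest}, as she does for every genuine challenge, and obtains ``not in $\mathcal S$.''
\item[(R2)] A party is about to accept an authenticated message that the other party did not send under that key.
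\item[(R3)] A phase contains too many forged steps, as defined in Section~\ref{sec:pool}.
\end{enumerate}
After the first alarm she stops checking these conditions. Our algorithms use the output of a harvest only if both of its messages were genuine or an alarm has been raised. Until the first alarm, then, all ebits in use are exact, and the keys obtained by measuring them are uniform and secret. It follows that the first alarm is of type (R1) or (R2) only with negligible probability.

The algorithms keep pairs during intervals called windows and segments. A pair is \emph{retained} if some party still holds its half at the end of the window or segment in which it was sent, or at the end of the execution if that comes first. Nobody operates on the other pairs, and the referee tests all of them at the very end. A round is \emph{clean} if it is faithful and its unretained pairs pass this test.

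\begin{lemma}\label{lem:budget}
Suppose that Eve corrupts at most $B$ rounds. With certainty, at most $B$ rounds are unfaithful, and if there is no alarm then at least $N-B$ rounds are clean.
\end{lemma}

\begin{proof}
Purify the parties and the referee, and expand Eve's isometries. The final state is a linear combination of terms in which Eve applies a fixed Pauli pattern supported on at most $B$ rounds. In such a term, every round outside the support is faithful, and it is clean if there is no alarm. The projector onto a violation of the lemma annihilates each term, and hence their sum.
\end{proof}

\begin{lemma}\label{lem:hybrid}
Suppose that, except with negligible probability, the monitored execution has no alarm and leaves $\sA\sB\sR$ in the correct output state. Then the real execution has negligible error.
\end{lemma}

\begin{proof}
In the purified execution, the alarms are $O(N)$ projective measurements at fixed times, controlled on classical values. The final tests do not affect $\sA\sB\sR$, so we omit them. The real final vector is the branch with no alarm, plus one term for each possible first alarm. If an alarm has probability $p$, each of these terms has norm at most $\sqrt p$. So the real final vector is within $O(N\sqrt p)$ of the branch with no alarm.
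\end{proof}

To show that a harvest does not fail, we may treat Eve's errors as classical. Fix a lane and a window or segment $I$, at whose end Alice starts a harvest on $n$ of the pairs sent on that lane during $I$. In the \emph{probed} execution, the referee tests each pair sent on that lane during $I$ as soon as it arrives. A round of $I$ is \emph{intact} if it is faithful and this test succeeds. One of the $n$ pairs is \emph{usable} if its round is intact and Bob still holds his half at the end of $I$.

\begin{lemma}\label{lem:probe}
Suppose that at most $z$ of the pairs sent on this lane during $I$ are retained. For every $y$,
\begin{align*}
&\Pr[\text{$I$ has at least $y+z$ clean rounds, and Bob answers the genuine challenge with ``fail''}]\\
&\qquad\le\Pr_{\rm probed}[\text{$I$ has at least $y$ intact rounds, and fewer than $\gamma^2n$ pairs are usable}].
\end{align*}
Both events are understood to require that no alarm is raised before $I$ ends.
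\end{lemma}

\begin{proof}
Enlarge the first event by ignoring the tests on other lanes. Enlarge it again by letting Bob always answer the genuine challenge. His measurements and the tests on this lane can then be made at the end of $I$, since nothing else acts on these registers in the meantime.

For fixed Clifford unitaries, the enlarged event depends only on classical values, on tests of unretained pairs, and on which pairs pass. The corresponding projectors commute with the test of every pair. So testing all the pairs first does not change its probability. These tests can be moved back to the times of arrival, because during $I$ the pairs are only stored or discarded. In the resulting execution the event implies that at least $y$ rounds are intact. It also implies that fewer than $\gamma^2n$ pairs are usable, because every usable pair passes.
\end{proof}

\section{Noise Resilient Simulation with a Shared Pool}\label{sec:pool}

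In this section we prove Theorem~\ref{thm:pool}. The algorithm uses one lane.

\subsection{Statement of Algorithm}

\paragraph{The agenda.} Put $U_t=V_t=I$ for integers $t\notin[T]$. Alice has a qubit $\sQ_A$ and a pointer $p_A$, and Bob has a qubit $\sQ_B$ and a pointer $p_B$. All start at zero. There are five \emph{gates}.
\begin{itemize}
\item $\ga^+$ applies $U_{p_A+1}$ to $\sA\sQ_A$ and increments $p_A$. Its inverse $\ga^-$ applies $U_{p_A}^\dagger$ and decrements $p_A$.
\item $\gb^+$ and $\gb^-$ do the same for Bob, with $V$, $\sB\sQ_B$ and $p_B$.
\item $\gs$ swaps $\sQ_A$ and $\sQ_B$.
\end{itemize}
Alice owns $\ga^\pm$ and $\gs$, and Bob owns $\gb^\pm$.

An \emph{agenda} of length $n$ is a sequence $(P_0,g_1,P_1,\dots,g_n,P_n)$ of gates $g_i$ and Paulis $P_i$ on $\sQ_A\sQ_B$, to be executed from left to right. We ignore global phases. The initial agenda has trivial Paulis and consists of $N$ repetitions of $\ga^+,\gs,\gb^+,\gs$. Executing it produces the correct output. As operations are applied, the agenda changes as follows.
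\begin{itemize}
\item When a Pauli $P$ is applied, replace $P_0$ by $P_0P$.
\item When a gate $g$ is applied, it \emph{cancels} if $g=g_1$ and either $g=\gs$ or $P_0$ is trivial on the qubit that $g$ acts on. In that case delete $P_0$ and $g_1$, and replace $P_1$ by $P_1\cdot gP_0g^{-1}$. Otherwise prepend $(I,g^{-1})$.
\end{itemize}
These rules preserve the state and the pointers that would result from executing the agenda.

Let $m$ be the smallest length that the agenda has ever had. Its \emph{progress} is $4N-m$, and its \emph{excess} is $n-m$. Its last $m$ gates, and the Paulis that follow them, are as in the initial agenda. The agenda is \emph{finished} if
\[
\text{progress}\ge4(T+\text{excess}+1).
\]

\paragraph{Steps.} A \emph{step} uses two ebits and consists of the following operations.
\begin{enumerate}
\item Each party may apply a Pauli to its own qubit, followed by one of its gates $\ga^\pm$ or $\gb^\pm$.
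\item Bob teleports $\sQ_B$ to Alice.
\item If Alice has not yet applied a gate in this step, she may apply $\gs$.
\item Alice teleports $\sQ_B$ back to Bob.
\end{enumerate}
No teleportation corrections are made, so each teleportation applies a Pauli to $\sQ_B$, and each party's share of the step is a local operation. Each party appends its move and its measurement outcome to its \emph{log}, as one symbol of constant size. The two logs determine how the agenda changes.

A party chooses its move from a \emph{view}, which is a guess for the other party's log so far. From the view it computes the agenda. If it owns $g_1$, it applies $g_1$; when $g_1\ne\gs$, it first applies its own tensor factor of $P_0$. A party that does not own $g_1$, or that has no view, makes no move.

\paragraph{Parameters.} Let $\TC$ be the tree code of Lemma~\ref{lem:tree} for log symbols. Set
\[
\rho_j=2^{\lfloor\gamma j\rfloor}/\gamma,\qquad J=(\log N)/\gamma,\qquad w=\gamma^2K,\qquad h=\log(1/\gamma)+6/\gamma^3.
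\]
Each phase takes $L=(12+2h2^{g'})K$ ebits from the pool. Of these, $2K$ are used for teleportation. The rest are measured to give three authentication keys, a seed for Theorem~\ref{thm:walk}, and a random table $\tau:\{0,1\}^{g'}\to\{0,1\}^h$ for each of $K$ steps and each direction. The ratio $L/K$ does not depend on $b$. We choose $b$ so that
\[
(b-a)c\gamma^2K\ge(1/\gamma+1)L.
\]

\begin{algo}\label{alg:pool}
The parties start at level $0$, with the initial agenda and a pool of $JL$ ebits. They repeat the following phase until the agenda is finished at the end of a phase. All broadcasts are authenticated, and Alice begins each phase at a block boundary. Let $j$ be the level, let $\rho=\rho_j$, and let both logs be empty.
\begin{enumerate}
\item The next $K\rho$ rounds are the \emph{window}. It consists of $K$ steps of $\rho$ rounds each. Throughout the window Alice broadcasts $\START$, the number of its first round.

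\item Alice attends every step. Bob attends those that begin after he has accepted $\START$. When he first accepts $\START$ or $\CHECK$ (see below), he performs his teleportations for the steps that he has missed. He makes no moves in them, and he records $\bot$ as what he received.

\item A party attending step $u$ does the following.
\begin{enumerate}
\item It performs its operations using its current view. The view for step $1$ is the empty log.
\item It computes $\sigma=\TC(\text{its log})_u$, and it sends $(\sigma,\tau(\sigma))$ in every round of the step.
\item It considers the values that arrived in at least $\gamma\rho$ rounds of the step. If exactly one of them has the form $(\sigma',\tau(\sigma'))$, for the table of the incoming direction, it records $y_u=\sigma'$. Otherwise it records $y_u=\bot$.
\item It calls a log $x$ of length $u$ \emph{plausible} if, for every $s\le u$, we have $\TC(x)_v=y_v$ for more than $2\gamma(u-s+1)$ of the positions $v\in[s,u]$. Its view for step $u+1$ is the first plausible log, if there is one.
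\item It keeps its half of the pair sent in round $v_u\bmod\rho$ of the step, counting from $0$. Here $v_1,\dots,v_K$ are computed from the seed.
\end{enumerate}

\item After the window, Alice starts a harvest on her $K$ pairs. She broadcasts $\CHECK$, which contains the challenge and her log, until she accepts $\REPLY$.

\item On accepting $\CHECK$, Bob answers the challenge. He broadcasts $\REPLY$, which contains the answer and his log, until he accepts a message of the next phase.

\item On learning the other's log, each party updates the agenda. The phase \emph{succeeds} if the harvest did not fail and the agenda became shorter by at least $2\gamma K$. In that case the harvest is added to the pool and the level becomes $\max(0,j-1/\gamma)$. Otherwise the level becomes $j+1$. At the new level $j'$, all but $(J-j')L$ ebits of the pool are discarded.
\end{enumerate}
\end{algo}

A phase is \emph{completed} once Alice accepts $\REPLY$. Bob is ready for the next phase by then.

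A step is \emph{forged} in a given direction if, in 3(c), some value that the sender did not send arrives at least $\gamma\rho$ times and is consistent with the table. The referee raises alarm (R3) if a phase has more than $\gamma^3K/2$ forgeries, counting both directions.

\subsection{Proof of Theorem~\ref{thm:pool}}

Call a window \emph{rich} if at least a $12\gamma$ fraction of its rounds are clean. We prove the following lemma in Section~\ref{sec:window}.

\begin{lemma}\label{lem:window}
In a completed phase with no alarm, at most $w$ gates are prepended to the agenda. Moreover, except with negligible probability there is no alarm and every completed phase with a rich window succeeds.
\end{lemma}

\subsubsection{Algorithmic Complexity}

\begin{lemma}\label{lem:space}
Suppose that there is no alarm. After any number of completed phases, the level $j$ is less than $J$, the pool has $(J-j)L$ ebits, and the excess is at most $(j+1)w$.
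\end{lemma}

\begin{proof}
Reaching level $j\ge1$ requires a complete window at level $j-1$. Hence $\rho_j\le2\rho_{j-1}\le2N/K\le N$, which gives $j<J$.

A failed phase uses $L$ ebits and raises the level by one. A successful phase gains at least $L/\gamma$ ebits overall and lowers the level by at most $1/\gamma$. So the pool is always large enough.

By Lemma~\ref{lem:window}, a failed phase raises the excess by at most $w$. If the length reaches a new minimum during a successful phase, then the excess afterwards is at most $w$. If it does not, then the excess falls by at least $2\gamma K\ge w/\gamma$. In both cases the bound holds at the new level.
\end{proof}

The pool and the agenda therefore take $O(K\log N)$ memory. The logs, keys and kept pairs take $O(K)$, and the codes of Theorems~\ref{thm:list} and~\ref{thm:qecc} take $\poly(K)$. Views are found by exhaustive search in time $2^{O(K)}=\poly(T/\eta)$ and space $O(K)$. A party that would violate these bounds simply stops. By Lemma~\ref{lem:space}, this does not happen without an alarm.

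\subsubsection{Correctness}

We first check that a finished agenda gives the correct output.

\begin{lemma}\label{lem:finished}
If there is no alarm and the agenda is finished after a completed phase, then the final state of $\sA\sB\sR$ is correct.
\end{lemma}

\begin{proof}
Fix all classical values. Alice's operations commute with Bob's, so we may arrange them step by step in the listed order, even if Bob performed some of them late. A teleportation through an exact ebit, with a fixed outcome, acts as a scalar times a known Pauli. So $\sA\sB\sQ_A\sQ_B\sR$ is in tensor product with everything else, and executing the agenda on it would give the correct output.

Let $x$ be the excess. Executing the first $x$ gates leaves a suffix of the initial agenda. Since the whole agenda brings both pointers to $N$, these $x$ gates bring them to at least $\lfloor\text{progress}/4\rfloor\ge T+x+1$. Thus both pointers exceed $T$ throughout the execution of the agenda, and it acts only on $\sQ_A\sQ_B$. The state of $\sA\sB\sR$ is therefore already correct, and neither party makes another move.
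\end{proof}

\begin{lemma}\label{lem:progress}
Suppose that there is no alarm, that every completed phase with a rich window succeeds, and that at least $18\gamma N$ clean rounds occur after Alice starts Algorithm~\ref{alg:pool}. Then the agenda is finished after some completed phase.
\end{lemma}

\begin{proof}
Suppose not, so that phases continue to the end of the execution. For the moment, count an incomplete last phase as successful. We bound the clean rounds in three places.
\begin{itemize}
\item \emph{Failed windows.} They are not rich, so they contain at most $12\gamma N$ clean rounds.

\item \emph{Waits between windows.} A wait has at most two audible blocks, since the first delivers $\CHECK$ and the second delivers $\REPLY$. These $2K$ rounds are at most a $2\gamma$ fraction of the length of the preceding window. Inaudible blocks have at most $\gamma N$ clean rounds in all. So the waits contain at most $3\gamma N$ clean rounds.

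\item \emph{Successful windows at levels $j\ge1/\gamma$.} Consider $\Psi(j)=K\sum_{i<j}\rho_i$, which is nonnegative and starts at $0$. A failure raises it by the length of the window, so the increases total at most $N$. A success at level $j\ge1/\gamma$ lowers it by at least $K\rho_j/(2\gamma)$. So these windows have total length at most $2\gamma N$.
\end{itemize}
At least $\gamma N$ clean rounds remain. They lie in successful windows at levels below $1/\gamma$, each of length $K/\gamma$. The number $S$ of completed successful phases is therefore at least $\gamma^2N/K-1$.

Since the level stays below $J$, there are at most $S/\gamma+J$ failures. After the last completed phase, the progress is at least
\[
2\gamma KS-w(S/\gamma+J)=\gamma KS-wJ\ge\gamma^3N-\gamma K-wJ.
\]
The excess is at most $wJ\le K^2$, and $\gamma^3N\ge5T+\gamma^3K^{11}$. So the agenda is finished, a contradiction.
\end{proof}

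In Theorem~\ref{thm:pool}, Alice starts in the first round. By Lemma~\ref{lem:budget} at least $\eps N\ge18\gamma N$ rounds are clean. Lemmas~\ref{lem:window}, \ref{lem:progress} and~\ref{lem:finished} show that the monitored execution is correct except with negligible probability, and Lemma~\ref{lem:hybrid} transfers this to the real execution. The initial pool has $JL=O(K^2)$ ebits. This proves Theorem~\ref{thm:pool}.

\subsubsection{Proof of Lemma~\ref{lem:window}}\label{sec:window}

\paragraph{Alarms.} It remains to bound (R3). In each step and direction, at most $1/\gamma$ values arrive $\gamma\rho$ times. The table is fresh, so the conditional probability of a forgery, given the past, is at most $2^{-h}/\gamma$. A phase therefore has more than $\gamma^3K/2$ forgeries with probability at most
\[
2^{2K}(2^{-h}/\gamma)^{\gamma^3K/2}=2^{-K}.
\]
From now on assume that there is no alarm.

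\paragraph{Wrong moves.} Weight each step by its number of forgeries. Call $u$ \emph{tainted} if some interval ending at $u$ has weight more than $\gamma$ times its length. By Lemma~\ref{lem:cover}(a), at most $w/2$ steps are tainted.

Suppose that an incorrect log is plausible after step $u$, and that it first differs from the true log at $s$. A recorded symbol that is not forged is either $\bot$ or the true symbol. By Lemma~\ref{lem:tree}, the two encodings agree in at most $\gamma(u-s+1)$ positions of $[s,u]$. So more than $\gamma(u-s+1)$ of these steps are forged, and $u$ is tainted.

Hence, in step $1$ and after any untainted step, every view is correct. Only the owner of $g_1$ can then move, and its gate cancels. After a tainted step, at most two gates are prepended. This proves the first statement of the lemma.

\paragraph{Right moves.} Bob accepts $\START$ by the end of the first audible block. So the steps that he misses contain at most
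\begin{equation}\label{eq:missed}
\gamma K\rho+K+\rho\le3\gamma K\rho
\end{equation}
faithful rounds. Call a step \emph{good} if he attends it and it has at least $\gamma\rho$ faithful rounds. In a rich window the attended steps have at least $9\gamma K\rho$ faithful rounds, so at least $8\gamma K$ steps are good. In a good step with no forgery, both parties record the true symbol.

Call $u$ \emph{supported} if more than a $3\gamma$ fraction of every interval ending at $u$ consists of good steps. By Lemma~\ref{lem:cover}(b), at least $5\gamma K$ steps are supported. Suppose that $u<K$ is supported and untainted. Then more than a $2\gamma$ fraction of every interval ending at $u$ is good and free of forgeries. Both true logs are plausible, so both parties have correct views and a gate cancels in step $u+1$. The agenda therefore becomes shorter by at least
\[
(5\gamma K-w/2-1)-w\ge2\gamma K.
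\]

\paragraph{The harvest.} Apply Lemma~\ref{lem:probe} with $z=K$ and $y=11\gamma K\rho$. A rich window has at least $y+z$ clean rounds. Consider the probed execution, given the history before the window. During the window the seed affects only which halves are kept. It is therefore independent of which steps Bob attends and of which rounds are intact, and we fix these.

If at least $y$ rounds are intact, then by~\eqref{eq:missed} at least $8\gamma K\rho$ of them lie in attended steps. Let $f_u(v)$ indicate that Bob attends step $u$ and that its round $v\bmod\rho$ is intact. Since $\rho$ divides $2^K$, the averages of these functions sum to at least $8\gamma K$. By Theorem~\ref{thm:walk}, at least $7\gamma K\ge\gamma^2K$ pairs are usable except with negligible probability. A union bound over the phases completes the proof. \qed

\section{Noise Resilient Simulation with Nothing Shared}\label{sec:plain}

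We now prove Theorem~\ref{thm:main} by creating the initial pool over the channel. Let $B=(\frac12-\eps)N$.

\subsection{Statement of Algorithm}

Divide the rounds into \emph{frames} of $F=K^5$ rounds, \emph{groups} of $M=K^3$ frames, and $r=1/\gamma$ \emph{segments} of $\gamma N$ rounds. A segment has $2^H$ groups, where $H<K$. We add $r\Lambda$ lanes, indexed by $(k,\ell)\in[r]\times[\Lambda]$. To \emph{hold} a frame is to keep one's halves of all pairs sent on these lanes during that frame. The following procedure is run in every segment.

\begin{algo}[Tournament]\label{alg:tournament}\leavevmode
\begin{enumerate}
\item Alice arranges the groups of the segment, in order, as the leaves of a complete binary tree. Every node has a list of $M$ \emph{champions}. The champions of a leaf are its frames.

\item When the last frame under an internal node ends, she chooses its champions. For each $i\in[M]$, a fresh coin decides which child's $i$'th champion becomes the $i$'th champion of the node.

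\item She holds the champions of the maximal completed nodes and the frames so far of the current group. There are at most $M(H+1)\le K^4$ of these. In every frame she broadcasts their numbers, including that of the current frame, as one block of length $F$.

\item Bob reads each entry on his decoded list as a set of at most $K^4$ frames. He \emph{hears} a frame if it belongs to one of these sets. At the end of frame $t$, his confidence in a frame $s\le t$ is
\[
\#\{\text{frames in }[s,t]\text{ in which he heard }s\}-\gamma(t-s+1).
\]
He holds $s$ from its arrival, and he drops it the first time in the segment that this confidence is not positive.
\end{enumerate}
\end{algo}

The $i$'th champion of any node is the $i$'th frame of some group, so the $M$ champions are distinct.

\begin{algo}\label{alg:plain}
The parties run the tournaments and, on separate tracks, the following.
\begin{enumerate}
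\item At the end of segment $i$, Alice starts a harvest on each of the added lanes, using the $MF$ pairs in the champions of the root. The message $\CHECK_i$ lists these champions and all of the challenges. She broadcasts it with confidences, with block length $MF$, for the rest of the execution.

\item At the end of each segment $k>i$, Bob goes through his table for $\CHECK_i$. He treats its $\ell$'th entry as though it were genuine, and he answers that entry's challenge for lane $(k,\ell)$. The message $\REPLY_{i,k}$ lists the entries that he used and his answers. He broadcasts it with confidences, with block length $MF$, for the rest of the execution.

\item A party \emph{confirms} a message when its confidence exceeds $B+\gamma N$. Harvest $(i,k,\ell)$ is \emph{valid} if Bob used the true $\CHECK_i$ and did not fail. Bob learns whether it is valid by confirming $\CHECK_i$. Alice learns this by confirming $\REPLY_{i,k}$, and she then carries out her last step of the harvest.

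\item Each harvest known to be valid supplies two authentication keys and a pool of $JL$ ebits. For each harvest that she knows to be valid, Alice broadcasts $\HELLO$ on its own track, authenticated with the first key. Bob listens on the tracks of the harvests that he knows to be valid.

\item When Bob first accepts a $\HELLO$, he commits to that one harvest. From then on he broadcasts $\ACK$ with its second key, and he is ready to run Algorithm~\ref{alg:pool} with its pool. When Alice accepts an $\ACK$, she starts Algorithm~\ref{alg:pool} with the corresponding pool.
\end{enumerate}
\end{algo}

A valid harvest yields $\Omega(K^8)$ ebits, which is more than the $JL+4K$ needed. Bob uses each lane of each segment at most once.

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Algorithmic Complexity}

\begin{lemma}\label{lem:hold}
Each party holds $O(K^5)$ frames at any time, whatever Eve does.
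\end{lemma}

\begin{proof}
There are constantly many segments, so it suffices to consider one. Alice holds at most $K^4$ of its frames. At the end of frame $t$, consider the frames $s$ that Bob holds with $2^e\le t-s+1<2^{e+1}$. Each was heard more than $\gamma2^e$ times in the last $2^{e+1}$ frames. He hears at most $2K^4/\gamma$ frames at a time, so there are at most $4K^4/\gamma^2$ such $s$. Now sum over the at most $K$ values of $e$.
\end{proof}

The frames held take $O(K^{10})$ qubits. There are constantly many tables, each with $O(K^8)$ bits, and all coding takes time $\poly(K)$ per block. The numbers of tracks and lanes and their sizes are constants, so $q$ is a constant. Together with Section~\ref{sec:pool}, this gives the stated bounds on rounds, memory and time.

\subsubsection{Correctness}

By Lemmas~\ref{lem:conf} and~\ref{lem:budget}, a confirmed message is genuine with certainty. So the parties use only harvests whose two messages were genuine, as Section~\ref{sec:tools} requires, and an alarm has negligible probability. If there is no alarm, then Alice can accept an $\ACK$ only for the harvest to which Bob has committed.

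Call a segment \emph{rich} if at least a $5\gamma$ fraction of its rounds are clean. We prove the following lemma in Section~\ref{sec:tournament}.

\begin{lemma}\label{lem:tournament}
Except with negligible probability, Bob never answers a genuine challenge from a rich segment with ``fail.''
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that there is no alarm and that the conclusions of Lemmas~\ref{lem:window} and~\ref{lem:tournament} hold. By Lemma~\ref{lem:budget}, the number of clean rounds is at least
\[
N-B=B+2\eps N\ge B+40\gamma N.
\]
We count how many of them can pass before Alice starts Algorithm~\ref{alg:pool}. The count also shows that each of the following stages is reached.
\begin{enumerate}
\item Let $i$ be the first rich segment. The earlier segments have at most $5\gamma N$ clean rounds, so at most $6\gamma N$ have passed when segment $i$ ends.

\item Let $k$ be the first segment by whose end more than $2\gamma N$ further clean rounds have passed. The total is now at most $9\gamma N$. By Lemma~\ref{lem:conf}, the true $\CHECK_i$ is in Bob's table, say as entry $\ell$. By Lemma~\ref{lem:tournament}, harvest $(i,k,\ell)$ is valid.

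\item Consider the first group boundary by which more than $B+3\gamma N$ further clean rounds have passed. Since $MF\le\gamma N$, the total is at most $B+13\gamma N$. By Lemma~\ref{lem:conf}, Bob has confirmed $\CHECK_i$ and Alice has confirmed $\REPLY_{i,k}$. Both now know that this harvest is valid.

\item After one more audible block of length $K$, Bob has committed to some harvest. After a second, Alice has accepted his $\ACK$. This takes at most $\gamma N+2K\le2\gamma N$ clean rounds.
\end{enumerate}
At least $25\gamma N$ clean rounds remain. Lemmas~\ref{lem:progress} and~\ref{lem:finished} show that the output is correct, and Lemma~\ref{lem:hybrid} completes the proof.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:tournament}}\label{sec:tournament}

Fix a segment and one of the added lanes; there are constantly many choices. By Lemma~\ref{lem:hold}, the number of retained pairs on this lane is $O(K^{10})\le\gamma^2N$. Apply Lemma~\ref{lem:probe} with $z=\gamma^2N$ and $y=4\gamma^2N$. It suffices to show the following in the probed execution, except with negligible probability: if at least a $4\gamma$ fraction of the rounds of the segment are intact, then at least $\gamma^2MF$ pairs are usable.

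Call a frame \emph{good} if it has at least $\gamma F$ intact rounds. Call an interval of frames \emph{dense} if more than a $\gamma$ fraction of them are good. We identify each node $v$ with the interval of frames under it, and we define
\[
D_v=\{s\in v:\ [s,t]\text{ is dense for every }t\in v\text{ with }t\ge s\}.
\]
The set $D_v$ is determined before Alice tosses the coins for $v$. An \emph{initial part} of $D_v$ is the set of its elements up to some frame, and it may be empty.

\begin{lemma}\label{lem:prefix}
If $v$ has children $v_0$ and $v_1$, in this order, then every initial part of $D_v$ is the union of an initial part of $D_{v_0}$ and an initial part of $D_{v_1}$.
\end{lemma}

\begin{proof}
We have $D_v\cap v_1=D_{v_1}$ and $D_v\cap v_0\subseteq D_{v_0}$. It suffices to show that $D_v\cap v_0$ is an initial part of $D_{v_0}$. Let $s<s'$ lie in $D_{v_0}$, with $s'\in D_v$. For $t\in v_1$, the interval $[s,t]$ is the union of the dense intervals $[s,s'-1]$ and $[s',t]$. So it is dense, and $s\in D_v$.
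\end{proof}

\begin{lemma}\label{lem:sample}
Except with negligible probability, for every node $v$ of height $e$ and every initial part $X$ of $D_v$, the number of champions of $v$ in $X$ is at least
\[
M\left(\frac{|X|}{|v|}-\frac{e\gamma}{K}\right).
\]
\end{lemma}

\begin{proof}
For a leaf this holds with equality. For an internal node $v$, condition on everything that happens before its coins are tossed, and fix an initial part $X=X_0\cup X_1$ as in Lemma~\ref{lem:prefix}. The number of champions of $v$ in $X$ is a sum of $M$ independent indicators. Its mean is the average of the numbers of champions of $v_0$ in $X_0$ and of $v_1$ in $X_1$. By Hoeffding's inequality, it falls more than $\gamma M/K$ below its mean with probability at most
\[
\exp(-2\gamma^2M/K^2)=\exp(-2\gamma^2K).
\]
There are at most $N$ nodes, each with at most $N+1$ initial parts, so a union bound excludes all such deviations. The claim follows by induction on $e$.
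\end{proof}

Suppose that a $4\gamma$ fraction of the rounds are intact. Then at least a $3\gamma$ fraction of the frames are good. By Lemma~\ref{lem:cover}(b), applied to left endpoints, at least a $2\gamma$ fraction of the frames lie in $D_{\rm root}$. Since $H<K$, Lemma~\ref{lem:sample} shows that at least $\gamma M$ champions of the root lie in $D_{\rm root}$.

Let $s$ be one of them. Alice announces $s$ in every frame of the segment from $s$ onwards, and Bob hears it in each of these frames that is good. Every interval $[s,t]$ in the segment is dense, so his confidence in $s$ stays positive and he holds $s$ at the end. The interval $[s,s]$ is dense as well, so $s$ is good and contains at least $\gamma F$ usable pairs. In total at least $\gamma^2MF$ pairs are usable. \qed

\end{document}
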